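# How Much Work Does a Primal Interior Point Method Need Beyond Its Factorizations?

Claude

*Autonomous unpublished manuscript*

**Abstract.** Gao, Liu, Ye and Udell showed that a primal interior point method (IPM) can stop refactorizing its normal matrix near a non-degenerate optimum. We give a primal IPM that halves the duality gap with one factorization, without non-degeneracy and at any distance from the optimum. For every sparsity pattern and elimination order, its remaining work is nearly linear in the size of the sparse orthogonal factor. Consequently, a linear program with $n$ variables and treewidth $\tau$ can be solved in $\tilde O(n\tau^{\omega-1}\log(1/\varepsilon))$ expected arithmetic operations. This improves the previous bound $\tilde O(n\tau^{(\omega+1)/2}\log(1/\varepsilon))$ and matches the cost of the factorizations.

## 1 Introduction

Let $A\in\mathbb R^{m\times n}$ with $1\le m<n$. We study the linear programs (LP)

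$$
\text{(P)}\quad \min\ \langle c,x\rangle\ \text{ s.t. } Ax=b,\ x\ge0,
\qquad
\text{(D)}\quad \max\ \langle b,y\rangle\ \text{ s.t. } A^\top y+s=c,\ s\ge0 .
$$

A primal IPM spends its time factorizing the normal matrix $AX^2A^\top$ and working with the factors. Gao, Liu, Ye and Udell [11] proposed to cache one factorization and reuse it. For non-degenerate LPs, their main complexity result (Theorem 3.3 there) is

$$O\big(n^3k^\star+n^{2.5}\log^2(1/\varepsilon)\big).$$

Here $k^\star$ counts the iterations before reuse begins. It is about $\sqrt n$ times the logarithm of a condition number.

Faster algorithms are now known for dense LPs. For sparse LPs, however, the best bounds in terms of treewidth still exceed the cost of a fast factorization by a power of the treewidth. This leads to the following question.

> *Can a primal IPM use one factorization per bit of accuracy, and do everything else in time nearly linear in the size of the factor?*

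We show that it can.

**Contributions.**

- An elimination order gives each column of $A$ a height $\tau_i\le m$, and the orthogonal factor has at most $\sum_i\tau_i$ nonzeros. Our method halves the gap with one factorization, costing $\tilde O(\sum_i\tau_i^{\omega-1})$, and $\tilde O(\sum_i\tau_i)$ further operations (**Theorem 3.2**).
- For treewidth $\tau$, the total is $\tilde O(n\tau^{\omega-1}\log(1/\varepsilon))$ (**Corollary 3.1**). No starting point is required (**Corollary 4.1**).
- Under the hypotheses of [11], the method finds the exact optimum with $O(1+k^\star/\sqrt n)$ factorizations, in place of about $k^\star$ (**Corollary 4.2**).

In the table, $L$ is the logarithm of the relative accuracy, and $\tau\le m$.

| Method | Arithmetic operations |
|---|---|
| Gao, Liu, Ye, Udell [11], non-degenerate LPs | $O(n^3k^\star+n^{2.5}L^2)$ |
| Jiang, Kyng, Zöcklein [13] | $n^{\omega+o(1)}L$ |
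| Dong, Lee, Ye [10] | $\tilde O(n\tau^2L)$ |
| Gu, Song [12] | $\tilde O(n\tau^{(\omega+1)/2}L)$ |
| This paper | $\tilde O(n\tau^{\omega-1}L)$ |

With $\omega<2.372$ [2], the exponent of $\tau$ falls from $1.686$ to $1.372$. With the recently announced $\omega\le9/4$ [17], it falls from $1.625$ to $1.25$, up to an arbitrarily small constant.

### 1.1 Related Work

**Reusing factorizations.** Partial updating goes back to Karmarkar [14]. Combined with preconditioned conjugate gradients, it gives $O(n^3L/\log n)$ operations with standard linear algebra [3].

The closest work is that of Jiang, Kyng and Zöcklein [13]. They compute one dense projection matrix per constant-factor step, and recenter with $\tilde O(n^2)$ steps of randomized coordinate mirror descent. We take from them the use of importance-sampled coordinate steps against a frozen projection, and our bound reduces to theirs for dense square problems. We do not recenter accurately. Instead we average the iterates, which lowers the number of coordinate steps to $O(n\log n)$ and makes a sparse factor useful.

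**Arithmetic complexity of sparse LPs.** The algorithms of [10, 12] adapt the robust short-step IPM of [8] to a changing sparse Cholesky factor. Better bounds than ours are known for some other structures, including tall dense LPs [5] and LPs with planar-type separators [9].

**Other ingredients.**

- Our residual is that of Douglas–Rachford splitting [16], and multiplicative updates of a central pair appear in [18].
- Stochastic multiplicative weights with non-uniform steps are used in [7, 15].
- Sampling through a tree of sketches, in a way that hides the sketches from the iterates, follows [6, 10].

### 1.2 Notations

We write $e$ for the all-one vector, and $X=\operatorname{diag}(x)$, $W=\operatorname{diag}(w)$. Inverses and inequalities of vectors are entrywise. For positive weights $w$, let

$$\bar w=\sum_iw_i,\qquad \langle p,q\rangle_w=\sum_iw_ip_iq_i,\qquad \|p\|_w^2=\langle p,p\rangle_w .$$

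The number $\omega\in[2,3]$ is any exponent such that $k\times k$ matrices can be multiplied in $O(k^\omega)$ operations. The symbol $\tilde O$ hides powers of $\log n$ only. As in [11], we count exact arithmetic operations. Comparisons and uniform or exponential random draws have unit cost.

## 2 Scaling Matrix and Sparse Factorization

Our standing assumption is the following.

**A1:** $A$ has full row rank, and both (P) and (D) are strictly feasible.

### 2.1 The Scaled Problem

**Definition 1 (Weighted wide neighborhood).** For integers $1\le w_i\le n$, let $\mathcal C_w$ be the set of strictly feasible $(x,y,s)$ with

$$x_is_i\ge \frac{w_i\langle x,s\rangle}{100\,\bar w}\quad\text{for all } i .$$

Equal weights give the usual wide neighborhood of the central path.

Fix $(x,y,s)\in\mathcal C_w$, and put

$$\mu=\frac{\langle x,s\rangle}{100\,\bar w},\qquad a_i=\frac{x_is_i}{\mu w_i}.$$

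Then $a\ge e$ and $\langle e,a\rangle_w=100\bar w$. We represent a new pair as

$$x^+=Xu,\qquad s^+=\mu WX^{-1}v,\qquad\text{so that}\qquad x_i^+s_i^+=\mu w_iu_iv_i. \tag{1}$$

Let $Z=W^{-1}XA^\top$. Let $Q$ be the $w$-orthogonal projection onto the range of $Z$, and let $P=I-Q$. Computing $Q$ amounts to factorizing $Z^\top WZ=AX^2W^{-1}A^\top$, the primal normal matrix of the weighted barrier.

The pair (1) satisfies the linear constraints exactly when $Q(u-e)=0$ and $P(v-a)=0$. We then call $(u,v)$ *affinely feasible*. For such pairs $\langle u-e,v-a\rangle_w=0$, so the scaled gap is an affine function:

$$\langle u,v\rangle_w=\langle a,u\rangle_w+\langle e,v\rangle_w-100\bar w. \tag{2}$$

### 2.2 Elimination Forests

**Definition 2 (Elimination forest).** An elimination forest is a rooted forest on the rows of $A$ in which the nonzero rows of each column lie on one path to a root. Let $\ell(i)$ be the deepest nonzero row of column $i$. The *height* $\tau_i$ is the depth of $\ell(i)$, where roots have depth one. A zero column has height one.

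The elimination tree of any Cholesky ordering of the normal matrix is an example. In that case, row $i$ of the orthogonal factor of $Z$ is supported on the path from $\ell(i)$ to the root. A single path through all rows is always an elimination forest, with $\tau_i\le m$.

We order the columns by the position of $\ell(i)$ in a depth-first traversal, with zero columns last.

**Lemma 2.1 (Cached factorization).** *Let $A$ have full row rank and let $x\ge0$. In $\tilde O(\sum_i\tau_i^{\omega-1})$ operations one can either detect that $Z$ is rank deficient, or compute $U,V\in\mathbb R^{n\times m}$ and a triangular matrix $R$ such that:*

1. *$Z=UR$, $V^\top U=I$ and $Q=UV^\top$.*
2. *Column $j$ of $U$ and of $V$ is supported in an interval $K_j$, and each index $i$ lies in $O(\tau_i\log n)$ of these intervals.*
3. *Products with $U,V,R^{-1}$ and their transposes cost $\tilde O(\sum_i\tau_i)$.*

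## 3 Primal Interior Point Method with a Cached Factor

### 3.1 The Residual under a Frozen Projection

The state of the method is a scaled primal vector $\xi>0$, which need not be feasible. Write $\zeta=\xi^{-1}$, and define

$$r=Q(\xi-e)+P(a-\zeta),\qquad u=\xi-r,\qquad v=\zeta+r. \tag{3}$$

The first term of $r$ is the infeasibility of $\xi$. The second is the projected gradient of the barrier function $\langle a,\xi\rangle_w-\sum_iw_i\log\xi_i$.

The pair $(u,v)$ is affinely feasible, because

$$u-e=P(\xi-e)-P(a-\zeta),\qquad v-a=Q(\xi-e)-Q(a-\zeta).$$

It may have negative entries. Its gap is

$$G:=\langle u,v\rangle_w=\bar w+\langle\xi-\zeta,r\rangle_w-\|r\|_w^2. \tag{4}$$

### 3.2 Halving the Gap by Coordinate Steps

We describe the method in continuous time. The state changes only when a coordinate fires, so a run is a sequence of single-coordinate updates.

**Algorithm 1: Halving the gap with a cached factor**

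> **input** $(x,y,s)\in\mathcal C_w$ and the factorization $Q=UV^\top$
>
> **set** $\xi=e$, $\Lambda=40\lceil\log_2n\rceil$ and $T=50\Lambda$
>
> **for** $t\in[0,T]$, coordinate $i$ fires at rate $\lambda_i=250(\xi_i+\zeta_i+r_i^2)$
>
> **when** $i$ fires, replace $\xi_i$ by $\xi_i(1-r_i/\lambda_i)$
>
> **output** the pair (1) defined by
> $$u^+=\frac{\Lambda e+\int_0^Tu\,dt}{\Lambda+T},\qquad v^+=\frac{\Lambda a+\int_0^Tv\,dt}{\Lambda+T}$$

The residual is never required to be small. Its time integral is close to $-\log\xi$, so its time average is small in every coordinate. The contribution of the starting pair $(e,a)$ absorbs this average and makes the output positive.

**Theorem 3.1.** *Algorithm 1 has a stopping time $\sigma\le T$ with the following properties.*

1. *On every run, $\int_0^\sigma\sum_iw_i\lambda_i\,dt=O(\bar w\log n)$.*
2. *With probability at least $4/5$, we have $\sigma=T$, the output lies in $\mathcal C_w$, and $\langle x^+,s^+\rangle\le\frac12\langle x,s\rangle$.*

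With equal weights, part 1 gives $O(n\log n)$ expected firings. In general it bounds the expected work when a firing of $i$ costs $w_i$. This is why we choose the barrier weights to match the heights.

### 3.3 Sampling from the Cached Factor

One update can change every entry of $r$, so we cannot store the rates. We sample from them using the interval structure of $U$.

**Lemma 3.1.** *Suppose $w_i\ge\tau_i$ for all $i$. Given the factorization, Algorithm 1 has an implementation that stops after $\tilde O(\bar w)$ operations. With probability at least $1/2$, it returns a point of $\mathcal C_w$ with at most half the original gap.*

### 3.4 Total Complexity

**Algorithm 2: Primal IPM with one factorization per halving**

> **input** $(x,y,s)\in\mathcal C_w$ and $\varepsilon>0$
>
> **while** $\langle x,s\rangle>\varepsilon$:
>
> 1. Factorize $Z=W^{-1}XA^\top$ by Lemma 2.1.
> 2. Repeat Algorithm 1 until its output lies in $\mathcal C_w$ and halves the gap.
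> 3. Move to that output.

**Theorem 3.2 (Main theorem).** *Assume A1. Let an elimination forest be given, together with integer weights $\tau_i\le w_i\le n$ and a point of $\mathcal C_w$ with gap $g_0>\varepsilon$.*

*Then Algorithm 2 returns a strictly feasible point with gap at most $\varepsilon$ after at most $\lceil\log_2(g_0/\varepsilon)\rceil$ factorizations. Each factorization costs $\tilde O(\sum_i\tau_i^{\omega-1})$ operations and is followed by $\tilde O(\bar w)$ expected further operations.*

*In particular, for $w_i=\tau_i$ the expected total is*

$$\tilde O\Big(\sum_{i=1}^n\tau_i^{\omega-1}\,\big\lceil\log_2(g_0/\varepsilon)\big\rceil\Big).$$

The *dual graph* of $A$ joins two rows when they are both nonzero in some column. Its treewidth is the parameter used in [10, 12].

**Corollary 3.1.** *Suppose we are given a tree decomposition of the dual graph with width $\tau\ge1$ and $O(n)$ bags. From a point of the usual wide neighborhood, gap $\varepsilon$ is reached in $\tilde O(n\tau^{\omega-1}\lceil\log_2(g_0/\varepsilon)\rceil)$ expected operations. Only $\tilde O(n\tau)$ operations per halving are spent outside the factorization.*

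*Remark 1.* A dense $\tau\times\tau$ linear system is an LP with $2\tau$ variables and treewidth less than $\tau$. A smaller exponent of $\tau$ would therefore solve polynomially conditioned dense systems faster than matrix multiplication.

## 4 Starting and Stopping the Method

### 4.1 Initialization

An auxiliary LP supplies a point of the weighted neighborhood while increasing the heights by at most one.

**Corollary 4.1.** *Let $A$ have full row rank, and let an elimination forest be given. Suppose (P) has an optimal solution $x^\star$, and $\Gamma\ge1$ is a known bound on $\|c\|_\infty$ and $\|x^\star\|_\infty$. For $\varepsilon\in(0,1]$, one can compute $x'$ with*

$$Ax'=b,\qquad x'\ge-\varepsilon e,\qquad\langle c,x'\rangle\le\langle c,x^\star\rangle+\varepsilon$$

*in $\tilde O(\sum_i\tau_i^{\omega-1}\log(n\Gamma/\varepsilon))$ expected operations. If some feasible point satisfies $\varepsilon e\le\hat x\le\Gamma e$, then $x'>0$.*

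The last condition plays the role of the inner radius in [10, 12].

### 4.2 Non-degenerate Problems

We now compare directly with [11], under its non-degeneracy assumption.

**A2:** The optimal partition $(\mathcal B,\mathcal N)$ has $|\mathcal B|=m$, and $A_{\mathcal B}$ is nonsingular.

That paper starts from a primal point $x_1$ for which some dual feasible $s$ has $\|X_1s/\mu_1-e\|\le1/\sqrt2$. It sets $\mu_k=(1-\theta)^{k-1}\mu_1$ with $0<\theta\le1/\sqrt{2n}$. Its index $k^\star$ is the first $k$ such that

$$\mu_k\le\frac{\theta\,\sigma_{\min}(A_{\mathcal B}X^\star_{\mathcal B})\,\min_{j\in\mathcal N}s_j^\star}{16\,n\,\|A\|\,\big(1+\|A_{\mathcal B}^{-1}\|\,\|A_{\mathcal N}\|\big)}. \tag{5}$$

**Corollary 4.2.** *Assume A1 and A2, start from the same point, and use equal weights $w_i=\tau_{\max}:=\max_j\tau_j$. After each halving, test whether the $m$ largest entries of $x$ form an optimal basis. This finds the exact optimum with $O(1+k^\star/\sqrt n)$ factorizations and $\tilde O\big(n\tau_{\max}^{\omega-1}(1+k^\star/\sqrt n)\big)$ expected operations.*

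## 5 Conclusions

With one cached factorization per halving of the gap, the remaining work of a primal IPM is nearly linear in the size of the orthogonal factor. This brings LPs of small treewidth down to the cost of their factorizations.

We do not prove the stronger statement with the Cholesky factor in place of the orthogonal factor. The Cholesky factor can be much smaller, as it is for planar problems. Our algorithm is randomized and its constants are not optimized. We make no claim about bit complexity or practical speed.

# Appendix

Appendix A proves the results of Sections 2 and 3. Appendix B proves those of Section 4.

## A Proof of Results in Sections 2 and 3

### A.1 Auxiliary Results

We use three standard facts.

**(F1) Dynkin's formula.** Consider a function of a jump process and its time integrals, stopped so that the rates and all values stay bounded. If its drift is nonpositive, it is a supermartingale. The expected total cost of the jumps equals the expected integral of their cost rate.

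**(F2) Ville's inequality.** A nonnegative right-continuous supermartingale with initial value $Y_0>0$ reaches $\kappa Y_0$ with probability at most $1/\kappa$.

**(F3) Random sign sketches** [1]. Let $\Pi$ have $k$ rows of independent uniform signs. For a fixed vector $p$ and $0<\epsilon\le1/2$, the quantity $\|\Pi p\|^2/k$ lies in $[(1-\epsilon)\|p\|^2,(1+\epsilon)\|p\|^2]$ except with probability at most $2e^{-k\epsilon^2/8}$.

### A.2 Proof of Lemma 2.1

**Blocks.** Split the forest into heavy paths by joining each non-leaf vertex to one child with the most descendants. Cut these paths again between depths $2^c-1$ and $2^c$, for every $c\ge1$. Call the resulting pieces *blocks*. A path to a root contains at most $\log_2m$ non-heavy edges and at most $\log_2m$ cuts, so it meets $O(\log n)$ blocks.

For a block $J$, let $I_J$ be the set of columns $i$ of $A$ such that $\ell(i)$ lies in the subtree of the top vertex of $J$. Say that $J'$ is *above* $J$ if its top is a proper ancestor of the top of $J$. The following properties hold.

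- The set $I_J$ is an interval, and the column block $Z_J$ vanishes outside it.
- If $J'$ is above $J$, then $I_J\subseteq I_{J'}$. If neither of two distinct blocks is above the other, their intervals are disjoint.
- Each index $i$ lies in $O(\log n)$ sets $I_J$.
- For $i\in I_J$ we have $|J|\le\tau_i$, since the cuts make $|J|$ at most the depth of its top.
- We have $|J|\le|I_J|$, since the rows of $A$ are independent.

**Orthogonalization.** Process the blocks in order of decreasing depth of their tops. At block $J$, let $U_J$ be the current $Z_J$ and put

$$V_J=WU_J(U_J^\top WU_J)^{-1}.$$

For every $J'$ above $J$, replace $Z_{J'}$ by $Z_{J'}-U_J(V_J^\top Z_{J'})$. These are invertible column operations, and they preserve all the stated supports.

The update makes each block above $J$ $w$-orthogonal to $U_J$. Later updates preserve this, because a later block is either above $J$ or has a disjoint interval. The blocks $U_J$ are therefore mutually $w$-orthogonal. Some Gram matrix $U_J^\top WU_J$ is singular exactly when $Z$ is rank deficient.

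In the full-rank case, the multipliers $V_J^\top Z_{J'}$ and identity diagonal blocks form $R$. This proves part 1. Part 2 follows with $K_j=I_J$ for $j\in J$. The off-diagonal blocks of $R$ have total size

$$\sum_J\sum_{J'\text{ above }J}|J||J'|\le\sum_J|I_J|\sum_{J'\text{ above }J}|J'|=\tilde O\Big(\sum_i\tau_i\Big).$$

Together with part 2, this gives part 3.

**Cost.** For a pair $(J,J')$, put $t=\max(|J|,|J'|)$. If $|I_J|\ge t$, the products cost $O(|I_J|t^{\omega-1})$ by splitting into $t\times t$ pieces. Otherwise, using $|J|\le|I_J|$, they cost

$$O(t|I_J|^{\omega-1})\le O(|I_J|t^{\omega-1}).$$

Computing $V_J$ costs $\tilde O(|I_J||J|^{\omega-1})$. Each $i\in I_J$ has $\tau_i\ge t$, and each $i$ takes part in $O(\log^2n)$ pairs. The total is $\tilde O(\sum_i\tau_i^{\omega-1})$. ∎

### A.3 Proof of Theorem 3.1

**Drifts.** Write $\mathcal L$ for the drift and put $\delta_i=r_i/\lambda_i$. Since $\xi_i+\zeta_i\ge2$, we have $|\delta_i|\le1/2$. Thus $\xi$ stays positive, and $(1-\delta_i)^{-1}\le1+\delta_i+2\delta_i^2$. It follows that

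$$\mathcal L\xi_i=-\xi_ir_i,\qquad \mathcal L\zeta_i\le\zeta_ir_i+\frac{2\zeta_ir_i^2}{\lambda_i}\le\zeta_ir_i+\frac{\min(\zeta_i,r_i^2)}{125}. \tag{6}$$

Let $\Phi=\langle e,\xi+\zeta\rangle_w$. By (6) and (4),

$$\mathcal L\Phi\le-\langle\xi-\zeta,r\rangle_w+\tfrac1{125}\|r\|_w^2\le\bar w-G-\tfrac12\|r\|_w^2. \tag{7}$$

**The stopping time.** Define

$$\rho(t)=\int_0^tr,\qquad H_t=100\Lambda\bar w+\int_0^tG,$$

$$Y_t=\Phi_t+H_t+\frac12\int_0^t\|r\|_w^2+\bar w(T-t).$$

Then $Y_0=2\bar w+150\Lambda\bar w\le152\Lambda\bar w$. Let $\sigma$ be the first time at which

$$t=T,\qquad\text{or}\qquad\|\rho(t)\|_\infty\ge\Lambda,\qquad\text{or}\qquad Y_t\ge10Y_0 .$$

For $t\le\sigma$, continuity gives $\|\rho(t)\|_\infty\le\Lambda$. Since $a\ge e$,

$$\Lambda e+\int_0^tu\ \ge\int_0^t\xi\ \ge0,\qquad \Lambda a+\int_0^tv\ \ge\int_0^t\zeta\ \ge0. \tag{8}$$

After division by $\Lambda+t$, the two vectors on the left form an affinely feasible pair. By (2), its gap is $H_t/(\Lambda+t)$. The pair is nonnegative, so $H_t\ge0$.

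All four terms of $Y_t$ are therefore nonnegative for $t\le\sigma$. Before $\sigma$ we have $\xi_i,\zeta_i\le\Phi\le10Y_0$, and a jump changes each of them by a factor of at most two. The stopped process is thus bounded and has bounded rates, so (F1) applies.

**Part 1.** By $a\ge e$, (2) and (3),

$$\Phi\le\langle a,\xi\rangle_w+\langle e,\zeta\rangle_w=G+100\bar w+\langle a-e,r\rangle_w .$$

For $t<\sigma$ we have $\langle a-e,\rho(t)\rangle_w\le100\Lambda\bar w$. Integrating gives $\int_0^t\Phi\le H_t+100T\bar w$, and hence

$$\int_0^t\sum_iw_i\lambda_i=250\int_0^t\big(\Phi+\|r\|_w^2\big)\le250\,(2Y_t+100T\bar w)=O(\Lambda\bar w).$$

Letting $t$ increase to $\sigma$ proves part 1.

**Part 2.** By (6) and (7), the following processes, stopped at $\sigma$, are nonnegative supermartingales:

$$Y_t,\qquad \xi_i(t)\exp(\rho_i(t)),\qquad \zeta_i(t)\exp(-\rho_i(t)-t/125).$$

The last $2n$ of them start at one. By (F2), with probability at least

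$$1-\frac1{10}-\frac{2n}{20n}=\frac45,$$

we have $Y_t<10Y_0$ throughout, and the other $2n$ processes stay below $20n$. Assume this event holds.

Use $\xi_i\zeta_i=1$, the bound $\xi_i,\zeta_i\le10Y_0\le1520\Lambda n^2$, and $T/125=0.4\Lambda$. They give

$$|\rho_i(\sigma)|\le\ln(30400\,\Lambda n^3)+0.4\Lambda\le0.9\Lambda .$$

The last step holds because $\Lambda\ge40$ and $\ln n\le\Lambda/40$. Neither of the two early stopping conditions has occurred, so $\sigma=T$.

By (8), the output is positive. By Cauchy–Schwarz,

$$u_i^+v_i^+\ge\frac{\int_0^T\xi_i\,\int_0^T\zeta_i}{(\Lambda+T)^2}\ge\Big(\frac{50}{51}\Big)^2>0.9 .$$

Its scaled gap satisfies

$$\langle u^+,v^+\rangle_w=\frac{H_T}{51\Lambda}\le\frac{1520}{51}\,\bar w<30\bar w .$$

By (1), we obtain $\langle x^+,s^+\rangle<0.3\langle x,s\rangle$ and

$$x_i^+s_i^+>0.9\,\mu w_i>\frac{w_i\langle x^+,s^+\rangle}{100\bar w}.$$

Thus the output belongs to $\mathcal C_w$. ∎

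### A.4 Proof of Lemma 3.1

**Entries of the residual.** Write

$$r=d+Uz,\qquad d=a-\zeta,\qquad z=V^\top(\xi+\zeta-e-a).$$

We store $d$ and $z$. A firing of $i$ changes one entry of $d$ and $\tilde O(w_i)$ entries of $z$. Evaluating $r_i$ also costs $\tilde O(w_i)$.

**Sketches.** Divide the indices into $O(\log n)$ classes $C=\{i:2^c\le w_i<2^{c+1}\}$. Over each nonempty class, in the given order, build a binary tree of depth at most $h=\lceil\log_2n\rceil$. Each node $I$ is a run of consecutive elements of its class.

Draw one $k\times n$ sign matrix $\Pi$, with $k=O(\log^3n)$ specified below. Let $\Pi_I$ consist of its columns in $I$.

Consider a column $j$ of $U$ whose interval $K_j$ meets a node $I$ of class $C$. Call $j$ *inside* $I$ if $K_j\cap C\subseteq I$, and *crossing* otherwise. A crossing interval contains the first or last element of $I$. By Lemma 2.1, only $\tilde O(2^c)$ columns cross $I$.

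Precompute $\Pi_IU_{I,j}$ for every pair with $K_j\cap I\ne\emptyset$. This costs $\tilde O(\bar w)$, since each index belongs to $O(\log n)$ nodes. At each node maintain

$$\Pi_Id_I+\sum_{j\text{ inside }I}z_j\,\Pi_IU_{I,j}. \tag{9}$$

The nodes that a given column is inside form at most one path in each tree. A firing of $i$ therefore updates all the vectors (9) in $\tilde O(w_i)$ operations.

Adding the crossing terms to (9) gives $\Pi_Ir_I$. We can thus compute

$$E_I=\|\Pi_Ir_I\|^2/k$$

in $\tilde O(2^c)$ operations. No column crosses a root, so $E_C$ costs only $\tilde O(1)$.

Call $\Pi$ *accurate* at a state if $|E_I-\|r_I\|^2|\le\|r_I\|^2/(4h)$ for every node $I$.

**Firing.** The part $250(\xi_i+\zeta_i)$ of the rates is stored explicitly and sampled with a tree of partial sums.

For the remaining part, each class $C$ makes proposals at rate $750E_C$. A proposal descends its tree, choosing between two children in proportion to their values $E_I$. It reaches an index $i$ with a probability $q_i$ that we compute during the descent. We then fire $i$ with probability

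$$\frac{r_i^2}{3E_Cq_i}. \tag{10}$$

If a required quotient is undefined, or (10) exceeds one, we abort. The next event is drawn from the sum of all these rates in $\tilde O(1)$ operations.

Suppose $\Pi$ is accurate and $r_C\ne0$. Then

$$q_i\ge\Big(1-\frac1{2h}\Big)^h\frac{r_i^2}{\|r_C\|^2}\ge\frac{r_i^2}{2\|r_C\|^2},\qquad \frac34\|r_C\|^2\le E_C\le\frac54\|r_C\|^2 .$$

So (10) is at most one, and accepted proposals fire $i$ at rate exactly $250r_i^2$. If $r_C=0$, the class makes no proposals. The total firing rate is therefore exactly $\lambda_i$. Including rejected proposals, the cost per unit time is $\tilde O(\sum_iw_i\lambda_i)$.

**Independence from the sketch.** Fix $\Pi$. Until the first state at which $\Pi$ is inaccurate, the implementation has the same law as the ideal process of Algorithm 1. That ideal process does not depend on $\Pi$.

By Theorem 3.1 and (F1), the ideal process visits $O(n^2\log n)$ states in expectation up to time $\sigma$. Apply (F3), with $\epsilon=1/(4h)$, to these states and the at most $2n$ nodes. For a sufficiently large $k=O(\log^3n)$, the probability of any inaccuracy up to $\sigma$ is at most $1/10$.

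Theorem 3.1 also bounds the expected work, up to $\sigma$ or the first inaccuracy, by $\tilde O(\bar w)$. We abort after ten times this bound. By Markov's inequality, this loses probability at most $1/10$. The implementation therefore succeeds with probability at least

$$\frac45-\frac1{10}-\frac1{10}>\frac12 .$$

**Output.** The integrals of $\xi_i$ and $\zeta_i$ are updated only when $i$ fires, using a time stamp. Since (3) is affine in $(\xi,\zeta)$, one application of $Q$ then gives $u^+$ and $v^+$. Finally,

$$y^+=R^{-1}V^\top W^{-1}X(c-s^+).$$

These steps cost $\tilde O(\bar w)$. ∎

### A.5 Proof of Theorem 3.2 and Corollary 3.1

Every completed run of Algorithm 1 returns an affinely feasible pair. Positivity, membership in $\mathcal C_w$ and the gap can be checked in $O(n)$ operations. By Lemma 3.1, a halving takes at most two independent runs in expectation, all using the same factorization. Lemma 2.1 bounds the cost of that factorization. This proves the theorem.

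For the corollary, we use the standard construction of [4]. Choose a centroid bag of the tree decomposition, place its unassigned rows on a path, and recursively attach the remaining components below that path. The recursion has depth $O(\log n)$ and costs $\tilde O(n\tau)$.

Rows that are adjacent in the dual graph are comparable in the resulting forest. It is therefore an elimination forest, with all heights $O(\tau\log n)$. Apply the theorem with equal weights $w_i=\max_j\tau_j$. ∎

## B Proof of Results in Section 4

### B.1 Proof of Corollary 4.1

Put

$$w_i=\tau_i+1,\qquad E=\Gamma^2(\bar w+1),\qquad B=(n+1)\Gamma^2,\qquad M=2500\,\bar wE/\varepsilon .$$

Consider the auxiliary LP

$$
\begin{aligned}
\min\quad&\langle c,x\rangle+M\langle w,p+q\rangle\\
\text{s.t.}\quad&A(x+p-q)=b,\qquad\langle w,x\rangle+t=\Gamma(\bar w+1),\qquad x,p,q,t\ge0 .
\end{aligned}
$$

Its matrix has full row rank. Place the new row above all roots of the forest. Give $x_i,p_i,q_i$ the weight $w_i$, and give $t$ the weight one. These weights dominate the new heights and sum to at most $4\bar w$.

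**Starting point.** Lemma 2.1, with $X=W=I$, gives the minimum-norm solution $x^0=VR^{-\top}b$ of $Ax=b$. Since $\|x^0\|\le\|x^\star\|$, the vector $f=x^0-\Gamma e$ satisfies $\|f\|_\infty\le B$. Start from

$$x=\Gamma e,\qquad t=\Gamma,\qquad p=Be+f/2,\qquad q=Be-f/2 .$$

Use the multiplier zero on the original rows and $-MB/\Gamma$ on the new row. Each complementarity product, divided by its weight, lies in $[MB/2,3MB/2]$. This point is therefore in the weighted neighborhood, and its gap is at most $6MB\bar w$.

Theorem 3.2 reaches a gap $g\le\varepsilon$ within the claimed number of operations.

**Recovering a solution.** Let $x'=x+p-q$, so that $Ax'=b$. The point $x^\star$ extends to an auxiliary feasible point with $p=q=0$. Hence

$$\langle c,x\rangle+M\langle w,p+q\rangle\le\langle c,x^\star\rangle+\varepsilon .$$

Since $M\ge\Gamma$, this gives $\langle c,x'\rangle\le\langle c,x^\star\rangle+\varepsilon$. Every auxiliary feasible point has $|\langle c,x\rangle|\le E$. Thus $\|q\|_\infty\le3E/M\le\varepsilon$, and $x'\ge-\varepsilon e$.

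**Strict feasibility.** Now suppose $\hat x$ exists. It extends to an auxiliary feasible point with $p=q=0$, whose objective exceeds the current dual value by at most $2E+1\le3E$.

Let $s$, $s^q$ and $s^t$ be the dual slacks of $x$, $q$ and $t$. Then $\langle\hat x,s\rangle\le3E$, so $s_i\le3E/\varepsilon$. Dual feasibility gives

$$s_i^q=Mw_i+c_i-s_i+s^tw_i\ge M-4E/\varepsilon\ge M/2 .$$

Using $q_is_i^q\le g$ and the neighborhood condition $x_is_i\ge g/(400\bar w)$, we conclude that

$$q_i\le\frac{2g}{M}=\frac{g\varepsilon}{1250\,\bar wE}<\frac{g\varepsilon}{1200\,\bar wE}\le x_i .$$

Therefore $x'>0$. ∎

### B.2 Proof of Corollary 4.2

One factorization computes the dual slack that minimizes $\|X_1s/\mu_1-e\|$. The resulting pair lies in the usual wide neighborhood and has gap at most $2n\mu_1$.

Define

$$\kappa=\|A_{\mathcal B}^{-1}\|\,\|A_{\mathcal N}\|,\qquad g^\star=\frac{\min_{i\in\mathcal B}x_i^\star\cdot\min_{j\in\mathcal N}s_j^\star}{1+\kappa}.$$

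A feasible pair with gap $g$ satisfies $\langle x,s^\star\rangle\le g$. Hence

$$\|x_{\mathcal N}\|\le\frac{g}{\min_{j\in\mathcal N}s_j^\star},\qquad\|x_{\mathcal B}-x^\star_{\mathcal B}\|\le\kappa\|x_{\mathcal N}\| .$$

When $g<g^\star$, every entry of $x_{\mathcal B}$ therefore exceeds every entry of $x_{\mathcal N}$.

We have $\sigma_{\min}(A_{\mathcal B}X_{\mathcal B}^\star)\le\|A\|\min_{i\in\mathcal B}x_i^\star$, so (5) implies $\mu_{k^\star}\le g^\star/(16n)$. Also $1-\theta\ge4^{-\theta}$, since $\theta\le1/2$. After $\lceil2\theta k^\star\rceil=O(1+k^\star/\sqrt n)$ halvings, the gap is at most

$$2n\mu_14^{-\theta k^\star}\le2n\mu_{k^\star}<g^\star .$$

At that point the candidate basis is $\mathcal B$.

To test a candidate, apply Lemma 2.1 with $W=I$ and with $x$ equal to its indicator vector. Either the candidate is singular, or its basic primal and dual solutions are $VR^{-\top}b$ and $R^{-1}V^\top Xc$. Checking their feasibility decides optimality. Each test uses one further factorization, so Theorem 3.2 gives the stated total. ∎
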